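\documentclass[a4paper]{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FB}{\mathbf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Ad}{\mathrm{Ad}}
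\newcommand{\bsc}{\mathrm{bsc}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\lis}{\mathrm{lis}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}

\title{Distinction and Fargues--Scholze parameters\\
for Galois symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

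\begin{document}
\maketitle

\begin{abstract}
We prove the necessary conditions in Prasad's conjecture on Galois
distinction for Fargues--Scholze parameters. If an irreducible
representation is distinguished, its semisimple parameter is a base
change from the opposition group, and its contragredient and its
Galois conjugate lie in the same $L$-packet. The $p$-adic field, the
quadratic extension, the reductive group and the representation are
arbitrary. We also decompose the space of invariant linear forms
along the fiber of base change.
\end{abstract}

\section{Introduction}

\paragraph{Prasad's conjecture.}
Let $E/F$ be a quadratic extension of $p$-adic fields with nontrivial
automorphism $\sigma$. Let $H$ be a connected reductive group over
$F$, and put $G=\R_{E/F}H$ and $X=G/H$. Given a character $\omega$ of
$H(F)$, an irreducible smooth representation $\pi$ of $G(F)=H(E)$ is
called $\omega$-distinguished when $\Hom_{H(F)}(\pi,\omega)\neq0$, and
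$H(F)$-distinguished when this holds for $\omega=1$. According to the
relative Langlands program \cite{sv}, such representations should come
from a dual group of $X$.

To make this precise, Prasad \cite{pr} attaches to $H$ and $E/F$ a
quasi-split group $H^\op$ over $F$ and a character $\omega_H$ of
$H(F)$ of order at most two (see \S\ref{subsec. groups}). By Shapiro's
lemma, a Langlands parameter of $G$ is the same as a parameter of
$H_E$, defined on the Weil group $W_E$. It \emph{factors through}
${}^LH^\op$ if it is the restriction of a parameter
$W_F\ra{}^LH^\op$. Write $\pi^\vee$ for the contragredient of $\pi$,
$\pi^\sigma$ for its Galois conjugate, and $\Pi(\pi)$ for its
$L$-packet. The necessary conditions in Prasad's conjecture, as
isolated in \cite[Conjecture 1.1]{zh16}, are the following.

\begin{conj}\label{conj. main}
Let $\pi$ be $\omega_H$-distinguished. Then
\begin{enumerate}
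\item $\Pi(\pi^\vee)=\Pi(\pi^\sigma)$;
\item the parameter of $\pi$ factors through ${}^LH^\op$.
\end{enumerate}
\end{conj}

Zhang \cite{zh16} proved this for regular depth-zero supercuspidal
representations, assuming that $p$ is odd and that $H$ and $E/F$ are
unramified. He went on to study regular supercuspidal representations
of any depth \cite{zh20}. For these, under hypotheses on $p$, Wang
\cite{wa} proved Prasad's conjecture, including its multiplicity
formula, when $E/F$ is unramified, and for some particular groups when
$E/F$ is ramified. Beuzart-Plessis \cite{bp} treated the Steinberg
representation, and Beuzart-Plessis and Wan \cite{bpw} obtained
necessary conditions for discrete $L$-packets of symplectic and
special orthogonal groups. For general linear and unitary groups see
\cite{kab,flo} and the references in \cite{pr}.

The work closest to ours is that of Takaya and Lin \cite{tl}. They
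derive the factorization in (2) for Fargues--Scholze parameters of
Langlands--Shahidi type, and the multiplicity formula for
supercuspidal parameters. They assume the categorical local Langlands
correspondence, a local form of the period conjecture of \cite{bzsv},
and further expected properties of that correspondence.

\paragraph{Main results.}
Fargues and Scholze \cite{fs} attach a semisimple parameter
$\varphi_\pi$ to every irreducible representation $\pi$ of every
reductive $p$-adic group. We work with these parameters. Besides
${}^LH^\op$ we use a variant ${}^LX$ adapted to the trivial character.
It differs from ${}^LH^\op$ by a central sign.

\begin{thm}\label{thm. parameter}
Let $H$ be any connected reductive group over $F$, and $\pi$ any
irreducible smooth representation of $H(E)$.
\begin{enumerate}
\item If $\pi$ is $H(F)$-distinguished, then $\varphi_\pi$ factors
through ${}^LX$.
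\item If $\pi$ is $\omega_H$-distinguished, then $\varphi_\pi$ factors
through ${}^LH^\op$.
\end{enumerate}
\end{thm}

In particular $p=2$ is allowed, and both $H$ and $E/F$ may be wildly
ramified.

The fibers of $\pi\mapsto\varphi_\pi$ are in general larger than
$L$-packets. In \S\ref{subsec. packets} we use the Langlands
classification to cut them into smaller sets $\Pi(\pi)$. These are the
$L$-packets of any local Langlands correspondence that refines the one
in \cite{fs} and has the usual properties. Conjecture
\ref{conj. main}(1) holds for them.

\begin{thm}\label{thm. packets}
Let $H$ and $\pi$ be as above. If $\pi$ is $\omega_H$-distinguished or
$H(F)$-distinguished, then $\Pi(\pi^\vee)=\Pi(\pi^\sigma)$.
\end{thm}

Prasad remarks in the introduction of \cite{pr} that no way was known
to index invariant linear forms by the fiber of base change. The
result behind Theorem \ref{thm. parameter} gives such an indexing, and
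it applies to higher $\Ext$ groups too. Let $H$ be quasi-split. As in
\cite{zh16}, we consider all its extended pure inner twists $H_a$,
$a\in\FB(H)_\bsc$, together with the restriction map
$\res:\FB(H)_\bsc\ra\FB(H_E)_\bsc$. If $\res(a)=b$, then $H_a(F)$ is a
subgroup of $H_a(E)=H_b(E)$.

\begin{thm}\label{thm. decomposition}
Let $H$ be quasi-split, $b\in\FB(H_E)_\bsc$, and $\pi$ an irreducible
smooth representation of $H_b(E)$. For each $i\geq0$, the algebra of
excursion operators for parameters $W_F\ra{}^LX$ acts on
$$\mathsf{E}^i(\pi)=\bigoplus_{\res(a)=b}\Ext^i_{H_a(F)}(\pi,1).$$
Under this action
$$\mathsf{E}^i(\pi)=\bigoplus_\psi\mathsf{E}^i(\pi)_\psi,$$
where $\psi$ runs over the finitely many conjugacy classes of
extensions of $\varphi_\pi$ to a parameter $W_F\ra{}^LX$, and
$\mathsf{E}^i(\pi)_\psi$ is the localization at $\psi$. In particular
$\mathsf{E}^i(\pi)=0$ if $\varphi_\pi$ has no such extension.
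\end{thm}

These theorems leave some questions open. Theorem \ref{thm. parameter}
is Conjecture \ref{conj. main}(2) for parameters of the Weil group,
which is the setting of \cite{zh16}. For a parameter of
$W_E\times\SL_2(\BC)$ that is nontrivial on $\SL_2(\BC)$, it gives (2)
only for the semisimplification. We do not prove the finer statement,
and it is not a formal consequence. For instance, the parameter of the
Steinberg representation of $\GL_2(E)$ factors through ${}^LH^\op$ and
not through ${}^LX$, while its semisimplification factors through both.
We also do not compute the dimensions of the spaces
$\mathsf{E}^i(\pi)_\psi$, so we obtain no sufficient condition for
distinction. Finally, to restate our theorems for an explicitly
constructed correspondence, one needs its compatibility with \cite{fs}.
See \cite{hkw} for inner forms of $\GL_n$, \cite{bmhn,pe} for unitary
and orthogonal groups, and \cite{cf,fu} for tame supercuspidal
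representations. No such comparison is used in our proofs.

The proof rests on the following observation. The Fargues--Fontaine
curve of $E$ is an \'etale double cover of that of $F$, even when $E/F$
is ramified. A bundle on the cover that is a modification at $x$ of a
bundle from the base is also a modification at $\sigma x$ of another
bundle from the base. So, after taking periods, the action of $W_E$ on
Hecke operators extends to $W_F$, and excursion operators turn this
into an extension of the parameter. The group in which the extension
takes its values is first defined by Tannakian duality. We identify
it afterwards by testing on one principal series.

The use of periods on the stack of bundles comes from \cite{bzsv,tl}.
Excursion operators are due to V.~Lafforgue \cite{la}, and the form in
which we use them follows Lafforgue and Zhu \cite{lz}. The analogue of
our symmetry for $E=F\times F$ underlies the compatibility of
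$\varphi_\pi$ with contragredients in \cite{fs}. In a related spirit,
Mieda \cite{mi} used a Galois twisting operator on the Lubin--Tate tower
to compute signs of conjugate self-dual parameters.

\paragraph{Organization of this article.}
In \S\ref{sec. parameters} we define the $L$-groups and $L$-packets,
state the results of \cite{fs} that we need, and study the reversal of
modifications on the Satake category. The proofs are in
\S\ref{sec. distinction}. The geometric step is Proposition
\ref{prop. action}. It leads to Theorem \ref{thm. decomposition} in
\S\S\ref{subsec. excursion}--\ref{subsec. identification}. Theorem
\ref{thm. parameter} is deduced in \S\ref{subsec. proof}, and Theorem
\ref{thm. packets} in \S\ref{subsec. consequences}.

\paragraph{Notation and conventions.}
Fix a prime $\ell\neq p$ and an isomorphism of
$\Lambda=\overline{\BQ}_\ell$ with $\BC$. Square roots of powers of $p$
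are the positive ones. Representations and dual groups are over
$\Lambda$, and $\Rep$ denotes finite-dimensional algebraic
representations. Parabolic induction and Jacquet functors are
normalized.

Let $\epsilon:W_F\ra\BZ/2$ be the homomorphism with kernel $W_E$, and fix
$s\in W_F\setminus W_E$. Choose a finite Galois extension $F'/F$ that
contains $E$ and splits $H$. Put $Q=\Gal(F'/F)$ and $Q_E=\Gal(F'/E)$,
and write $\bar w$ for the image of $w\in W_F$ in $Q$. We use the finite
form of $L$-groups. Thus a parameter of $H_E$ is a homomorphism
$W_E\ra\wh H\rtimes Q_E$ lifting $w\mapsto\bar w$. It is semisimple if
the Zariski closure of its image is reductive. Conjugacy of parameters,
written $\sim$, means $\wh H$-conjugacy.

All v-stacks are over $k=\overline{\mathbb{F}}_p$. Let $\CX_S$ be the
Fargues--Fontaine curve of $F$ over a perfectoid space $S$. Then
$\CX'_S=\CX_S\times_FE$ is the curve of $E$. Let $\Div$ and $\Div'$ be
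their spaces of degree one divisors. The space $\Sigma=\Spd\BC_p$ is a
$W_F$-torsor over $\Div$, and $\Div'=\Sigma/W_E$ \cite[IV.7]{fs}. For
$x\in\Div'(S)$ with image $\bar x\in\Div(S)$, the preimage in $\CX'_S$
of the divisor $D_{\bar x}$ is $D_x\sqcup D_{\sigma x}$.

\section{$L$-parameters}\label{sec. parameters}

\subsection{The groups ${}^LH^\op$ and ${}^LX$}\label{subsec. groups}

Fix a $Q$-stable pinning of $\wh H$ with maximal torus $\wh T$. Let $C$
be the Chevalley involution that preserves the pinning. It commutes with
$Q$. Let $n_0$ be the Tits lift of the longest Weyl element. Then $n_0$
is fixed by $Q$ and by $C$, and
$$n_0^2=z:=(2\wh\rho)(-1)\in Z(\wh H),$$
where $2\wh\rho$ is the sum of the positive coroots of $\wh H$. Hence
$c=\Ad(n_0)\circ C$ is an involution that commutes with $Q$ and inverts
$\wh T$.

Both ${}^LH^\op$ and ${}^LX$ are semidirect products of $\wh H$ and $Q$.
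An element $\gamma\in Q$ acts by $\gamma C^{\epsilon(\gamma)}$ in
${}^LH^\op$, and by $\gamma c^{\epsilon(\gamma)}$ in ${}^LX$. Each group
contains $\wh H\rtimes Q_E$ with index two. Prasad's character
$\omega_H$ is the character of $H(F)$ attached by Langlands to the
cocycle $w\mapsto z^{\epsilon(w)}$ in $Z^1(W_F,Z(\wh H))$.

Let $\alpha$ be the automorphism
$(g,\gamma)\mapsto(\bar sC(g),\bar s\gamma\bar s^{-1})$ of
$\wh H\rtimes Q_E$. For a parameter $\varphi$ of $H_E$ and
$\zeta\in\{1,z\}$, consider the equations in $g\in\wh H$
\begin{equation}\label{equ. extension}
g\,\alpha(\varphi(w))\,g^{-1}=\varphi(sws^{-1})\quad(w\in W_E),
\qquad g\,\alpha(g)\,\zeta\,\bar s^2=\varphi(s^2).
\end{equation}

\begin{lem}\label{lem. extension}
The parameter $\varphi$ factors through ${}^LH^\op$ (resp.\ ${}^LX$) if
and only if \eqref{equ. extension} has a solution for $\zeta=1$
(resp.\ $\zeta=z$).
\end{lem}

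\begin{proof}
To extend $\varphi$ is to give an element $y$ above $\bar s$ with
$y\varphi(w)y^{-1}=\varphi(sws^{-1})$ for $w\in W_E$ and
$y^2=\varphi(s^2)$. The element $\bar s$ of ${}^LH^\op$ induces $\alpha$
and has square $\bar s^2$. The element $n_0^{-1}\bar s$ of ${}^LX$
induces $\alpha$ and has square $z\bar s^2$. Write $y$ as $g$ times this
element.
\end{proof}

The first equation in \eqref{equ. extension} says that $C\circ\varphi$
is conjugate to the Galois conjugate of $\varphi$.

\subsection{Fargues--Scholze parameters}\label{subsec. FS}

We use the following results of \cite{fs}. They hold over every
$p$-adic field, and we state each over the field where we mainly need it.

\paragraph{Sheaves.}
Each small v-stack $Y$ has a category
$D_\blacksquare(Y)=D_\blacksquare(Y,\Lambda)$ of solid complexes. For any
map $f$, the functor $f^*$ has a left adjoint $f_\natural$, which
satisfies base change and the projection formula \cite[VII.3.1]{fs}.
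If $K$ is a complete algebraically closed nonarchimedean field over $k$,
then pullback along $Y\times\Spa K\ra Y$ is fully faithful
\cite[VII.2.6]{fs}. This applies in particular to $Y\times\Sigma\ra Y$.

Let $\Bun_H$ and $\Bun'$ be the stacks of $H$-bundles on $\CX_S$ and on
$\CX'_S$. For basic $a$, the stratum $\Bun_H^a$ is open and isomorphic to
$[*/H_a(F)]$, and the full subcategory $D_\lis\subset D_\blacksquare$ of
this stratum is the derived category of smooth representations of
$H_a(F)$ \cite[III.4.5, VII.7.1]{fs}. Put $\CD=D_\lis(\Bun',\Lambda)$,
and let $i_b$ be the inclusion of a basic stratum of $\Bun'$.

\paragraph{The Satake category.}
For a finite set $I$ of legs, let $\CH^I$ be the local Hecke stack of $H$
over $\Div^I$. It classifies two $H$-bundles on the completion along the
legs, with a meromorphic isomorphism between them. Write $\CH$ when there
is one leg. Exchanging the two bundles is an involution $\sw$ of $\CH^I$.
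Over the locus where the legs are disjoint, $\CH^I$ is a product of
copies of $\CH$.

On the Satake category of $\CH^I$, restriction to this locus is fully
faithful. The exterior product extends uniquely to the fusion product,
which is also given by convolution. Its restriction to the diagonal
defines the tensor structure, whose commutativity constraint is modified
by a sign depending on the parity of the connected components
\cite[VI.9.3, VI.9.4]{fs}. Geometric Satake is a fully faithful tensor
functor $V\mapsto S_V$ on $\Rep((\wh H\rtimes Q)^I)$, compatible with
fusion and with extension of the local field \cite[VI.10, VI.11]{fs}.
It is constructed integrally. We tensor the morphism spaces with
$\Lambda$ and add direct summands. The kernel used for Hecke operators is
$$S'_V=\BD(S_V)^\vee\in D_\blacksquare(\CH^I),$$
where $\BD$ is relative Verdier duality and $(-)^\vee$ is the solid dual.
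The functor $V\mapsto S'_V$ is monoidal for convolution and compatible
with restriction to diagonals \cite[IX.2]{fs}.

\paragraph{Hecke operators.}
The global Hecke stack of $H_E$ has projections $p_1$ to $\Bun'$ and
$p_2$ to $\Bun'\times(\Div')^I$, and a map $q$ to the local Hecke stack.
For $A\in\CD$ and $V\in\Rep((\wh H\rtimes Q_E)^I)$, put
$$\mathbf{T}_V(A)=p_{2\natural}(p_1^*A\otimes q^*S'_V).$$
Over $\Bun'\times\Sigma^I$ this is the pullback of an object $T_VA$ of
$\CD$, and its descent datum gives an action of $W_E^I$ on $T_VA$. The
functor $T_V$ depends only on the restriction of $V$ to the diagonal
$\wh H$, and $V\mapsto T_V$ is a monoidal functor on $\Rep(\wh H)$. For
$V=V_1\boxtimes\dots\boxtimes V_n$, convolution identifies $T_V$ with the
composite of the $T_{V_j}$, taken in any order, and the $j$-th copy of
$W_E$ acts through $T_{V_j}$ \cite[IX.2.1--IX.2.4]{fs}.

\paragraph{Parameters.}
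Take such a $V$, elements $w_1,\dots,w_n\in W_E$, and $\wh H$-invariant
maps $v:\Lambda\ra V$ and $v^*:V\ra\Lambda$. The associated excursion
operator is
\begin{equation}\label{equ. excursion}
A\xrightarrow{\ T_v\ }T_VA\xrightarrow{(w_j)}T_VA
\xrightarrow{\ T_{v^*}\ }A.
\end{equation}
Let $\pi$ be an irreducible representation of $H_b(E)$. Then
$\varphi_\pi$ is the unique semisimple parameter, up to conjugacy, such
that for $A=i_{b\natural}\pi$ every operator \eqref{equ. excursion} is
the scalar
\begin{equation}\label{equ. function}
v^*\big((\varphi_\pi(w_1),\dots,\varphi_\pi(w_n))\,v\big).
\end{equation}
It depends only on the group $H_b$ and on $\pi$
\cite[IX.4.1, IX.7.1]{fs}.

By \cite[I.9.6]{fs}, $\pi\mapsto\varphi_\pi$ is the usual correspondence
for tori. It is compatible with twisting by characters, with
contragredients, and with passage to subquotients of a parabolic
induction. It is also compatible with passage to irreducible
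constituents of the pullback along a homomorphism that induces an
isomorphism of adjoint groups. By transport of structure,
$\varphi_{\pi^\sigma}$ is the Galois conjugate of $\varphi_\pi$. So if
$\varphi_\pi$ factors through ${}^LX$ or ${}^LH^\op$, then
\begin{equation}\label{equ. dual and conjugate}
\varphi_{\pi^\vee}\sim\varphi_{\pi^\sigma}.
\end{equation}

\subsection{$L$-packets}\label{subsec. packets}

Every irreducible representation of $H(E)$ is the Langlands quotient
$J(P,\tau,\nu)$ of some $\Ind_P(\tau\otimes|\cdot|^\nu)$. Here $P=MU$ is a
parabolic subgroup of $H_E$, $\tau$ is an irreducible tempered
representation of $M(E)$, and $\nu\in X^*_E(M)\otimes\BR$ is strictly
$P$-dominant. These data are unique up to conjugacy. We define
$$\Pi(J(P,\tau,\nu))=\left\{J(P,\tau',\nu):\ \tau'\text{ is tempered and }
\varphi_{\tau'}\sim\varphi_\tau\text{ as parameters of }M\right\}.$$
Since $J(P,\tau,\nu)^\vee=J(P^-,\tau^\vee,-\nu)$, contragredients permute
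these sets. So does Galois conjugation.

Suppose that a local Langlands correspondence is given for $H_E$ and its
Levi subgroups. Assume that it is compatible with the Langlands
classification, that it sends tempered representations to bounded
parameters, and that its semisimplification is $\pi\mapsto\varphi_\pi$.
Then its $L$-packets are the sets $\Pi(\pi)$, because a bounded parameter
of $W_E\times\SL_2(\BC)$ is determined by its semisimplification. This
explains the definition, but we do not assume that such a correspondence
exists.

\subsection{Reversing a modification}\label{subsec. switch}

\begin{lem}\label{lem. switch}
There is an algebraic group $\CK$ containing $\wh H\rtimes Q$ with index
two, and a surjection $\CK\ra Q\times\BZ/2$ with kernel $\wh H$ extending
the projection to $Q$, with the following property. For $V\in\Rep(\CK)$
there is an isomorphism $u_V:\sw^*S'_V\ra S'_V$ on $\CH$, natural in $V$,
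such that $u_V\circ\sw^*u_V=\id$ and:
\begin{enumerate}
\item For $V,V'\in\Rep(\CK)$ there is an isomorphism
$u_{V,V'}:\sw^*S'_{V\boxtimes V'}\ra S'_{V\boxtimes V'}$ that equals
$u_{V\otimes V'}$ over the diagonal and $u_V\boxtimes u_{V'}$ where the
two legs are disjoint.
\item If $\wh H$ acts trivially on $V$, then $S'_V$ is the local system on
the unit section given by $V|_Q$, and $u_V$ is the action of the
generator of $\BZ/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\CS$ be the essential image of $V\mapsto S_V$ for one leg. By
\cite[VI.12.1]{fs}, $\sw^*$ preserves the Satake category and acts on it
through an automorphism of the dual group that commutes with the Weil
group. We need only the consequence that $\sw^*$ preserves $\CS$. The
functor $\BD$ is the composite of $\sw^*$ and the tensor dual, and it is
compatible with fusion \cite[VI.8.2, VI.9.5]{fs}. Hence
$V\mapsto\BD(S_V)$ is a tensor equivalence from $\Rep(\wh H\rtimes Q)$ to
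the opposite category of $\CS$.

Where the legs are disjoint, $\sw$ is the product of the involutions for
the separate legs. By full faithfulness of restriction to this locus,
$\sw^*$ commutes canonically with fusion. This is compatible with
associativity, with commutativity and with the identity $\sw^2=\id$, as
one checks on the same locus. The sign in the commutativity constraint
causes no trouble, since $\sw$ preserves parity. So $\BZ/2$ acts on the
symmetric tensor category $\Rep(\wh H\rtimes Q)$.

The equivariant objects, with the forgetful fiber functor, form a neutral
Tannakian category. Its group $\CK$ is an extension of $\BZ/2$ by
$\wh H\rtimes Q$. Objects of $\Rep(Q)$ correspond to local systems on the
unit section, where $\sw$ is the identity. Their equivariant structures
form a tensor subcategory $\Rep(Q\times\BZ/2)$. This gives the surjection
and (2).

For $V\in\Rep(\CK)$, the sheaf $\BD(S_V)$ is $\sw$-equivariant. Taking
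solid duals gives $u_V$. Taking solid duals of the fusion product of two
equivariant structures gives $u_{V,V'}$, and (1) holds by the definition
of the tensor structure.
\end{proof}

Let $\CG\subset\CK$ be the preimage of
$\{(\gamma,\epsilon(\gamma)):\gamma\in Q\}$. It is an extension of $Q$ by
$\wh H$, and it contains $\wh H\rtimes Q_E$ with index two. We will show
in \S\ref{subsec. identification} that it is isomorphic to ${}^LX$.

\section{Distinction}\label{sec. distinction}

The group $H$ is quasi-split in
\S\S\ref{subsec. periods}--\ref{subsec. identification}.

\subsection{A rigidity lemma}

\begin{lem}\label{lem. rigidity}
Let $K$ be a complete algebraically closed nonarchimedean field over $k$,
and $f:Y\ra\Spa K$ a connected affinoid perfectoid space with sections
$y_0$ and $y_1$. Let $Y'$ be a small v-stack and
$B,B'\in D_\blacksquare(Y')$. If $d$ is a morphism between the pullbacks
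of $B$ and $B'$ to $Y'\times Y$, then $y_0^*d=y_1^*d$.
\end{lem}

\begin{proof}
By adjunction, base change and the projection formula, $d$ corresponds to
a map $B\otimes f_\natural\BZ_\ell\ra B'$ on $Y'\times\Spa K$. The section
$y_j$ gives a map $e_j:\BZ_\ell\ra f_\natural\BZ_\ell$ that splits the
augmentation, and $y_j^*d$ is obtained by composing with $e_j$. So it
suffices to prove $e_0=e_1$.

The complex $f_\natural\BZ_\ell$ lies in degrees $\leq0$, since $f^*$ is
exact. For every solid sheaf $N$ on $\Spa K$ we have
$\Gamma(Y,f^*N)=\Gamma(\Spa K,N)$. Indeed, for finite constant $N$ this is
the connectedness of $Y$. A general $N$ is a filtered colimit of
cofiltered limits of such sheaves \cite[VII.1.3]{fs}, and both sides
commute with these operations because $Y$ is qcqs. Hence the augmentation
$H^0(f_\natural\BZ_\ell)\ra\BZ_\ell$ is an isomorphism, and $e_0$ and $e_1$
agree on $H^0$. Global sections on the pro-\'etale site of $\Spa K$ are
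exact, so a map out of $\BZ_\ell$ is determined by its effect on $H^0$.
\end{proof}

\subsection{Periods}\label{subsec. periods}

Let $\iota:\Bun_H\ra\Bun'$ be pullback of bundles, $\CE\mapsto\CE_E$. For
$A\in\CD$ put
$$\Per(A)=\Hom_{D_\blacksquare(\Bun_H)}(\iota^*A,\Lambda).$$
This is a contravariant functor from $\CD$ to vector spaces.

Let $b\in\FB(H_E)$ be basic. Restriction multiplies Newton points by $2$,
so every $a\in\FB(H)$ with $\res(a)=b$ is basic. There are finitely many
such $a$, since the kernel of restriction on Kottwitz invariants is a
finitely generated group killed by $2$. The preimage under $\iota$ of the
stratum of $b$ is therefore the disjoint union of the open substacks
$[*/H_a(F)]$. By base change and adjunction,
\begin{equation}\label{equ. period}
\Per(i_{b\natural}\pi[-i])=\bigoplus_{\res(a)=b}\Ext^i_{H_a(F)}(\pi,1)
=\mathsf{E}^i(\pi).
\end{equation}

\begin{prop}\label{prop. action}
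For $V\in\Rep(\CK)$ and $A\in\CD$ there is a right action $\rho_V$ of $W_F$
on $\Per(T_VA)$, natural in $V$ and in $A$, with the following properties.
\begin{enumerate}
\item Its restriction to $W_E$ is induced by the action of $W_E$ on $T_VA$.
\item If $\wh H$ acts trivially on $V$, then $w$ acts on
$\Per(T_VA)=\Hom(V,\Per(A))$ by composition with the action of
$(\bar w,\epsilon(w))$ on $V$.
\item Let $V,V'\in\Rep(\CK)$. On the space
$$\Per(T_VT_{V'}A)=\Per(T_{V\otimes V'}A)=\Per(T_{V'}T_VA)$$
the actions $\rho_V$ and $\rho_{V'}$ commute, and
$\rho_{V\otimes V'}(w)=\rho_V(w)\rho_{V'}(w)$ for all $w\in W_F$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a symmetric description of the correspondence.}
Let $I$ have one or two elements, and let $W$ be $V$ or $V\boxtimes V'$
accordingly. For a map $Y\ra\Sigma^I$, let $\CM_Y$ be the stack of tuples
$(x,\CF,\CE,\beta)$. Here $x$ is a point of $Y$, $\CF$ is an $H$-bundle on
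$\CX'_S$, $\CE$ is an $H$-bundle on $\CX_S$, and $\beta:\CF\dra\CE_E$ is a
modification along $D_x=\sum_{j\in I}D_{x_j}$. Let $m:\CM_Y\ra\Bun'$ be the
map that remembers $\CF$. Base change and adjunction give
\begin{equation}\label{equ. family}
\Per_Y(W):=\Hom_{\Bun_H\times Y}(\iota^*\mathbf{T}_W(A),\Lambda)
=\Hom_{\CM_Y}(m^*A\otimes q^*S'_W,\Lambda).
\end{equation}
On $\Bun_H\times Y$, the object $\iota^*\mathbf{T}_W(A)$ is the pullback of
$\iota^*T_WA$. So there is a restriction map $\Per(T_WA)\ra\Per_Y(W)$. It
is bijective when $Y$ is a power of $\Sigma$ or a geometric point
$\Spa K$. Consequently it is injective whenever $Y$ has a geometric point.

Now assume that $D_x$ and $\sigma D_x$ are disjoint over $Y$. This is
automatic for one leg. Then $\CM_Y$ also classifies triples
$(x,\CF,\delta)$, where $\delta:\sigma^*\CF\dra\CF$ is a descent datum to
$\CX_S$, defined outside $D_x\cup\sigma D_x$ and meromorphic along this
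divisor. Indeed, given $(\CE,\beta)$, transport the descent datum of
$\CE_E$ through $\beta$. Conversely, given $\delta$, glue
$\CF|_{\CX'_S\setminus D_x}$ to $\sigma^*\CF|_{\CX'_S\setminus\sigma D_x}$
along $\delta$. The datum $\delta$ extends to the glued bundle, which
therefore descends to a bundle $\CE$. These constructions are mutually
inverse. The point is that the datum $(\CF,\delta)$ involves $x$ only
through its image $\bar x\in\Div^I$.

Under the same assumption, the \'etale map $\CX'_S\ra\CX_S$ identifies the
completion along $D_x$ with the completion along $D_{\bar x}$. So we may
regard $q$ as a map to $\CH^I$, and the kernel for $H_E$ as the pullback of
the kernel $S'_W$ for $H$. For one leg this is the compatibility of
geometric Satake with field extension, and for two legs it follows by
convolution. The map $q$ sends $(x,\CF,\delta)$ to the modification
$$\delta^{-1}:\CF\dra\sigma^*\CF,\quad\text{completed along }D_x.$$
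Replacing $x$ by $\sigma x$, with $(\CF,\delta)$ fixed, exchanges these two
completed bundles. By the cocycle condition it also replaces
$\delta^{-1}$ by $\delta$. In other words, it composes $q$ with $\sw$.

\emph{Step 2: one leg.}
Let $W_F$ act on $\CM_\Sigma$ by moving $x$ and fixing $(\CF,\delta)$. Then
$m$ is invariant. The map $q$ is equivariant, where $w$ acts on $\CH$ by
$\sw^{\epsilon(w)}$. So $u_V$ makes $m^*A\otimes q^*S'_V$ equivariant. By
\eqref{equ. family} we obtain an action $\rho_V$ on
$\Per_\Sigma(V)=\Per(T_VA)$, which we write on the right. It is natural in
$V$ and $A$. On $W_E$ it comes from the descent datum of $\mathbf{T}_V(A)$
along $\Sigma\ra\Div'$, which gives (1). Lemma \ref{lem. switch}(2) gives
(2).

\emph{Step 3: two disjoint legs.}
Define open subspaces $\Omega\subset\Omega_+\subset\Sigma^2$ by the
conditions
$$\Omega:\ D_{\bar x_1}\cap D_{\bar x_2}=\emptyset,\qquad
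\Omega_+:\ D_{x_1}\cap\sigma D_{x_2}=\emptyset.$$
Step 1 applies to both. The group $W_F^2$ acts on $\CM_\Omega$ by moving
$x$. Over $\Omega$ the local Hecke stack is a product, and $(w_1,w_2)$ acts
on it by $\sw^{\epsilon(w_1)}\times\sw^{\epsilon(w_2)}$. Using $u_V$ and
$u_{V'}$, we get an action of $W_F^2$ on $\Per_\Omega(V\boxtimes V')$.

We claim that the injection
$\Per(T_VT_{V'}A)\ra\Per_\Omega(V\boxtimes V')$ intertwines $\rho_V(w)$ with
the action of $(w,1)$. By convolution, $\Per_{\Sigma^2}(V\boxtimes V')$ is
the $\Hom$ group \eqref{equ. family} formed on the stack of chains
$$\CF\dra\CF_1\dra\CE_E.$$
Here the first modification is at $x_2$ and carries the kernel $S'_{V'}$,
and the second is at $x_1$ and carries $S'_V$. By Step 1, the second
modification is the same as a meromorphic descent datum $\delta_1$ on
$\CF_1$. The operator $\rho_V(w)$ for the object $T_{V'}A$ is induced by
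moving $x_1$, while $x_2$, $\CF\dra\CF_1$ and $\delta_1$ stay fixed, and by
applying $u_V^{\epsilon(w)}$ to the second kernel.

Over $\Omega$, composing the two modifications identifies the stack of
chains with $\CM_\Omega$. Under this identification $\delta$ is the
transport of $\delta_1$ to $\CF$, and the kernel is
$S'_V\boxtimes S'_{V'}$. So the automorphism just described is the action
of $(w,1)$. A parity sign in the identification of the kernels would not
affect this, because $u_V$ and $u_{V'}$ preserve parity components. This
proves the claim.

In the same way, $\rho_{V'}(w')$ corresponds to $(1,w')$. Hence $\rho_V$ and
$\rho_{V'}$ commute.

\emph{Step 4: the diagonal.}
The space $\Omega_+$ contains the diagonal $\Sigma$ and is stable under the
diagonal action of $W_F$. Fix $w\in W_F$. Moving both legs by $w$ and
applying $u_{V,V'}^{\epsilon(w)}$ defines an operator $\rho_+(w)$ on
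$\Per_{\Omega_+}(V\boxtimes V')$. By Lemma \ref{lem. switch}(1), it is
compatible with the action of $(w,w)$ over $\Omega$ and with
$\rho_{V\otimes V'}(w)$ over the diagonal. For
$e\in\Per(T_{V\otimes V'}A)$ put
$$d=\rho_+(w)(e|_{\Omega_+})-\big(\rho_V(w)\rho_{V'}(w)e\big)|_{\Omega_+}.$$
By Step 3, $d$ vanishes over $\Omega$. Its restriction to the diagonal is
$\rho_{V\otimes V'}(w)e-\rho_V(w)\rho_{V'}(w)e$. It thus suffices to show
that $d$ vanishes at one geometric point of the diagonal.

Now $d$ is a morphism on $\Bun_H\times\Omega_+$ between objects pulled back
from $\Bun_H$. By Lemma \ref{lem. rigidity}, we only have to find a
connected affinoid perfectoid space $Y$ over some $\Spa K$, and a map
$Y\ra\Omega_+$ that sends one $K$-point to the diagonal and another to
$\Omega$.

Take $K=\BC_p^\flat$, and let $y$ be the tautological $K$-point of
$\Sigma$. By Lubin--Tate theory \cite[II.2.2--II.2.4]{fs},
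$\Div'\times\Spa K$ is the quotient of the punctured perfectoid open unit
disc $\Delta^*$ by $E^\times$, with a uniformizer acting by a Frobenius.
Moreover $\Sigma\times\Spa K\ra\Delta^*$ is a torsor under a profinite
group. Choose a small closed disc $\Delta\subset\Delta^*$, centered at the
image of $y$, that misses the preimage of the point $\sigma y$ of $\Div'$.
This is possible because that preimage is closed. Let $Y$ be the connected
component through $y$ of the preimage of $\Delta$. It is affinoid
perfectoid, and $Y(K)\ra\Delta(K)$ is surjective. The $E^\times$-orbit of
the center meets $\Delta(K)$ in a compact set, while $\Delta(K)$ is not
compact. So $Y$ has a $K$-point $y'$ whose image in $\Div'$ is neither $y$
nor $\sigma y$. The map $t\mapsto(y,t)$ sends $Y$ into $\Omega_+$, the point
$y$ to the diagonal, and the point $y'$ to $\Omega$.
\end{proof}

\subsection{Excursion operators}\label{subsec. excursion}

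Let $\CZ_F$ be the affine $\Lambda$-scheme of homomorphisms of abstract
groups $W_F\ra\CG$ lifting $w\mapsto\bar w$. Define $\CZ_E$ in the same way
for $W_E\ra\wh H\rtimes Q_E$. The excursion algebras are
$$\CA_F=\CO(\CZ_F)^{\wh H},\qquad\CA_E=\CO(\CZ_E)^{\wh H},$$
and restriction of homomorphisms gives a map $\CA_E\ra\CA_F$. Since $\wh H$
is linearly reductive, $\CA_E$ is spanned by functions of the shape
\eqref{equ. function}. Here one may take $V_j\in\Rep(\CK)$, because
$\wh H\rtimes Q_E$ is closed in $\CK$.

We use the reconstruction theorem of Richardson and Lafforgue
\cite[Proposition 11.7]{la}, without its continuity assertion. It says that
the points of $\CA_F$ with values in an algebraically closed field
$\Lambda'\supset\Lambda$ correspond bijectively to the
$\wh H(\Lambda')$-conjugacy classes of semisimple elements of
$\CZ_F(\Lambda')$. The same holds for $\CA_E$.

\begin{prop}\label{prop. excursion}
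For every $A\in\CD$, the algebra $\CA_F$ acts on $\Per(A)$, and $\CA_E$ acts
through the operators induced by \eqref{equ. excursion}. Theorem
\ref{thm. decomposition} holds with $\CG$ in place of ${}^LX$.
\end{prop}

\begin{proof}
The category $\Rep(\wh H)$ is semisimple. So there is an algebraic
representation $\sM$ of $\wh H$, possibly of infinite dimension, with
$$\Per(T_VA)=\Hom_{\wh H}(V,\sM)$$
naturally in $V\in\Rep(\wh H)$. In particular $\Per(A)=\sM^{\wh H}$.

Let $V\in\Rep(\CK)$ and $w\in W_F$. For $V''\in\Rep(\wh H)$, the operator
$\rho_V(w)$ acts on
$$\Per(T_VT_{V''}A)=\Hom_{\wh H}(V'',\Hom(V,\sM)).$$
This action is natural in $V''$, because $\rho_V$ is natural in the object
of $\CD$. Hence it comes from an $\wh H$-equivariant endomorphism of
$\Hom(V,\sM)$. We write this endomorphism as a matrix
$$g_V(w)\in\End(V)\otimes\End(\sM),$$
where $h\otimes r$ acts by $f\mapsto r\circ f\circ h$.

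Apply Proposition \ref{prop. action}(3) to all the objects $T_{V''}A$. It
shows that the entries of $g_V(w)$ commute with those of $g_{V'}(w')$, and
that
$$g_{V\otimes V'}(w)=g_V(w)\otimes g_{V'}(w).$$
Let $R\subset\End(\sM)$ be the commutative algebra generated by all these
entries. The matrices $g_V(w)$ are invertible and natural in $V$, so
Tannakian duality gives an element $g(w)\in\CK(R)$. Since $\rho_V$ is a right
action, $g$ is a homomorphism. By Proposition \ref{prop. action}(2), $g(w)$
lies above $(\bar w,\epsilon(w))$. Thus $g\in\CZ_F(R)$.

The resulting map $\CO(\CZ_F)\ra\End(\sM)$ is $\wh H$-equivariant, because
each $g_V(w)$ is an equivariant endomorphism. Therefore $\CA_F$ acts on
$\sM^{\wh H}=\Per(A)$.

Let $w_1,\dots,w_n\in W_E$. By Proposition \ref{prop. action}(1), the $j$-th
copy of $W_E$ acts on $\Hom_{\wh H}(V_1\otimes\dots\otimes V_n,\sM)$ through
$g_{V_j}$ in the $j$-th slot. So \eqref{equ. excursion} acts on $\Per(A)$ as
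the element $v^*((g(w_1),\dots,g(w_n))v)$ of $R$. This proves the first
assertion.

Now take $A=i_{b\natural}\pi[-i]$ and $\varphi=\varphi_\pi$. Let
$\mathfrak m\subset\CA_E$ be the maximal ideal of $\varphi$. By
\eqref{equ. function} and \eqref{equ. period}, $\mathsf{E}^i(\pi)$ is a module
over $\CA_F/\mathfrak m\CA_F$. A homomorphism on $W_F$ is semisimple if and
only if its restriction to $W_E$ is, since the two Zariski closures have the
same identity component. By the reconstruction theorem, the
$\Lambda'$-points of $\CA_F/\mathfrak m\CA_F$ are therefore the conjugacy
classes of extensions of $\varphi$ to $W_F\ra\CG(\Lambda')$.

An extension is determined by its value at $s$, so the extensions form a
variety over $\Lambda$. If this variety is empty, then
$\CA_F/\mathfrak m\CA_F=0$ and $\mathsf{E}^i(\pi)=0$. Otherwise, fix an
extension over $\Lambda$. Its value at $s$ induces an involution of the
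centralizer $Z_\varphi$ of $\varphi$ in $\wh H$, and the classes of extensions
are parametrized by $H^1(\BZ/2,Z_\varphi)$. This set is finite and does not
change with $\Lambda'$, as $Z_\varphi$ is an algebraic group in characteristic
zero. So the spectrum of $\CA_F/\mathfrak m\CA_F$ consists of finitely many
$\Lambda$-points. The ring is then the product of its localizations at these
points, and its modules decompose accordingly. Finally, every extension is
continuous, because $W_E$ is open in $W_F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm. decomposition}}
\label{subsec. identification}

In view of Proposition \ref{prop. excursion}, the theorem follows from the
next proposition. We fix the isomorphism it provides once and for all,
independently of $\pi$.

\begin{prop}\label{prop. identification}
There is an isomorphism ${}^LX\simeq\CG$ of extensions of $Q$ by $\wh H$ that is
the identity on $\wh H\rtimes Q_E$.
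\end{prop}

\begin{proof}
In this proof $\bar s$ denotes the element $(1,\bar s)$ of ${}^LX$. It suffices
to find $y\in\CG$ above the image of $s$ in $Q$ that induces the same
automorphism of $\wh H\rtimes Q_E$ as $\bar s$ and satisfies $y^2=\bar s^2$.

Let $T\subset B$ be a maximal torus and a Borel subgroup of $H$ over $F$. Let
$T^\op\subset\R_{E/F}T$ be the torus defined by $\sigma(t)=t^{-1}$. Its
$L$-group is the subgroup $\wh T\rtimes Q$ of ${}^LX$. Let $\theta$ be a
character of $T^\op(F)$, with parameter $\psi_\theta:W_F\ra\wh T\rtimes Q$. The
restriction $\varphi_\theta$ of $\psi_\theta$ to $W_E$ is the parameter of the
character $\chi(t)=\theta(t/\sigma(t))$ of $T(E)$, which is trivial on $T(F)$.

We have $\delta_{B(E)}^{1/2}=\delta_{B(F)}$ on $B(F)$. So integration over the
closed orbit $B(F)\backslash H(F)$ is a nonzero $H(F)$-invariant linear form on
$\Ind_{B(E)}^{H(E)}\chi$. Hence some irreducible subquotient is
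$H(F)$-distinguished, and its parameter is $\varphi_\theta$. By Proposition
\ref{prop. excursion}, $\varphi_\theta$ extends to a homomorphism
$\psi:W_F\ra\CG$.

We next choose $\theta$. Given a finite set of nontrivial characters $\lambda$
of $\wh T$, we claim that there are $\theta$ and $w_1\in W_{F'}$ such that no
$\lambda$ kills $t_1=\varphi_\theta(w_1)$. View $\lambda$ as a cocharacter of
$T^\op$. If $w_1$ corresponds to $x\in F'^\times$ under class field theory, then
$$\lambda(t_1)=\theta\big(N_{F'/F}(\lambda(x))\big).$$
The homomorphism $N_{F'/F}\circ\lambda:\R_{F'/F}\BG_m\ra T^\op$ is nontrivial, and
so are all its powers. The torsion subgroup of $T^\op(F)$ is finite. By Zariski
density we can therefore choose $x$ so that all the elements
$N_{F'/F}(\lambda(x))$ have infinite order. The characters $\theta$ that kill a
given element of infinite order form a subgroup of infinite index. By
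B.~H.~Neumann's lemma, a group is not a finite union of subgroups of infinite
index. This proves the claim.

Let $\kappa$ be the automorphism of $\wh T$ induced by $\bar s$. The normalizer
of $\wh T$ in $\CG$ induces finitely many automorphisms $\kappa'$ of $\wh T$. By
the claim, we may assume that $t_1$ is regular and that
$\kappa'(t_1)\neq\kappa(t_1)$ whenever $\kappa'\neq\kappa$. We have
$$\psi(s)\,t_1\,\psi(s)^{-1}=\varphi_\theta(sw_1s^{-1})=\kappa(t_1).$$
Taking connected centralizers, we see that $\psi(s)$ normalizes $\wh T$. By the
choice of $t_1$, it acts on $\wh T$ by $\kappa$.

The group $\wh T\rtimes Q_E$ is generated by $\wh T$ and $\varphi_\theta(W_E)$. So
$\psi(s)$ and $\psi_\theta(s)$ induce the same automorphism of it, and both have
square $\varphi_\theta(s^2)$. Write $\psi_\theta(s)=t_2\bar s$ with
$t_2\in\wh T$, and put $y_1=t_2^{-1}\psi(s)$. Then $y_1$ acts on
$\wh T\rtimes Q_E$ as $\bar s$ does, and $y_1^2=\bar s^2$.

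The automorphisms $\Ad(y_1)$ and $\Ad(\bar s)$ of $\wh H$ agree on $\wh T$. Hence
$\Ad(y_1)=\Ad(t)\Ad(\bar s)$ for a unique $t\in\wh T/Z(\wh H)$. As $y_1$ and
$\bar s$ act in the same way on $Q_E$, the element $t$ is fixed by $Q_E$. As
$y_1^2=\bar s^2$, we have $t\kappa(t)=1$. Thus $t$ is fixed by $Q$ for the
original action of $Q$ on $\wh H$. This action permutes the simple roots, which
form a basis of the character group of $\wh T/Z(\wh H)$. So
$(\wh T/Z(\wh H))^Q$ is connected, and $t$ lifts to an element $t_3\in\wh T^Q$.
Then $t_3$ commutes with $Q_E$ and $\kappa(t_3)=t_3^{-1}$. The element
$y=t_3^{-1}y_1$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm. parameter}}\label{subsec. proof}

From now on $H$ is an arbitrary connected reductive group over $F$.

\paragraph{The trivial character.}
If $H$ is an extended pure inner twist of a quasi-split group, then (1) is
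contained in Theorem \ref{thm. decomposition}. This covers all groups with
connected center \cite[Proposition 10.4]{kot}.

In general, embed the center $Z$ of $H$ in an $F$-torus $Z_1$, and put
$H_1=(H\times Z_1)/Z$. The center of $H_1$ is $Z_1$. The subgroup $Z_1(E)H(E)$
has finite index in $H_1(E)$, and the same holds over $F$. So $\pi$ is a direct
summand of the restriction of an irreducible representation $\pi_1$ of $H_1(E)$.
The space of $H(F)$-coinvariants of $\pi_1$ is then nonzero. The abelian group
$H_1(F)/H(F)$ acts on it, and a subgroup of finite index acts by scalars. Hence
$\pi_1$ is $\eta$-distinguished for some character $\eta$ of $H_1(F)/H(F)$.

This group is a closed subgroup of $(H_1/H)(E)$, so we can extend $\eta$ to the
latter group and twist $\pi_1$ by $\eta^{-1}$. We may thus assume that $\pi_1$ is
$H_1(F)$-distinguished. Then \eqref{equ. extension} has a solution for
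$\varphi_{\pi_1}$ with $\zeta=z$. The map $\wh H_1\ra\wh H$ respects $\alpha$ and
$z$, and it sends $\varphi_{\pi_1}$ to $\varphi_\pi$. Lemma \ref{lem. extension}
now gives (1).

\paragraph{Prasad's character.}
We use a central extension of the kind introduced by Buzzard and Gee \cite{bg}.
Let $\wt H$ be the central extension of $H$ by $\BG_m$ whose dual group is
$$\wh{\wt H}=(\wh H\times\BG_m)/\langle(z,-1)\rangle,$$
with $Q$ acting trivially on $\BG_m$. The second factor gives a central
cocharacter $\wh\xi$ with $\wh\xi(-1)=z$, and dually a character
$\xi:\wt H\ra\BG_m$. The pullback of $\omega_H$ to $\wt H(F)$ is
$\omega_{E/F}\circ\xi$, where $\omega_{E/F}$ is the quadratic character of $E/F$.

Choose a unitary character $\mu$ of $E^\times$ extending $\omega_{E/F}$. Viewed as
a character of $W_E$, it satisfies
\begin{equation}\label{equ. mu}
\mu(sws^{-1})=\mu(w)^{-1},\qquad\mu(s^2)=-1,
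\end{equation}
because the inclusion $F^\times\subset E^\times$ corresponds to the transfer.

Suppose that $\pi$ is $\omega_H$-distinguished. Its inflation $\wt\pi$ to
$\wt H(E)$ is irreducible, by Hilbert's Theorem 90. The representation
\begin{equation}\label{equ. twist}
\pi'=\wt\pi\otimes(\mu\circ\xi)^{-1}
\end{equation}
is $\wt H(F)$-distinguished, and its parameter is
$\varphi'=\varphi_\pi\cdot(\wh\xi\circ\mu)^{-1}$. By (1), the equations
\eqref{equ. extension} for $\varphi'$ and $\zeta=z$ have a solution. Write it as
$g\,\wh\xi(t)$ with $g\in\wh H$.

The automorphism $\alpha$ inverts the image of $\wh\xi$, so $\wh\xi(t)$ drops out
of both equations. By \eqref{equ. mu}, the factors involving $\mu$ cancel in the
first equation, and $\varphi'(s^2)=z\,\varphi_\pi(s^2)$. Therefore $g$ solves
\eqref{equ. extension} for $\varphi_\pi$ and $\zeta=1$. This proves (2).
\hfill$\square$

\subsection{Consequences for $L$-packets}\label{subsec. consequences}

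To prove Theorem \ref{thm. packets} we pass from $\pi$ to its Langlands data. The
first half of the next proof is the geometric lemma for Galois pairs
\cite{lr,of}. For the distinction of standard modules of $\GL_n$, compare
\cite{gu}.

\begin{lem}\label{lem. langlands data}
Let $\pi$ be $H(F)$-distinguished. Then we can write $\pi=J(P,\tau,\nu)$ with
$P=MU$, where $M$ is defined over $F$, $\sigma\nu=-\nu$, and $\tau$ is
$M(F)$-distinguished.
\end{lem}

\begin{proof}
Put $\tau_\nu=\tau\otimes|\cdot|^\nu$. The standard module $\Ind_P\tau_\nu$ has a
nonzero $H(F)$-invariant linear form. The group $H(F)$ has finitely many orbits on
$P(E)\backslash H(E)$, so the subquotient attached to some orbit has such a form.
After conjugating $P$, Frobenius reciprocity gives
\begin{equation}\label{equ. orbit}
\Hom_{R(F)}\big(\tau_\nu\otimes\delta_{P(E)}^{1/2},\,\delta_{R(F)}\big)\neq0,
\qquad R=P\cap\sigma P.
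\end{equation}
The group $R$ is defined over $F$. Choose a maximal $F$-torus $T$ of $R$, which is
also maximal in $H$, and take for $M$ the Levi factor of $P$ containing $T$. Then
$M_1=M\cap\sigma M$ is a Levi factor of $R$ over $F$. It is also a Levi factor of
the parabolic subgroup $M\cap\sigma P$ of $M$, whose unipotent radical is
$M\cap\sigma U$.

Modulo $U\cap\sigma U$, the unipotent radical of $R$ is the product of
$M\cap\sigma U$ and $\sigma M\cap U$, and $\sigma$ exchanges these factors. So its
$F$-points map onto $(M\cap\sigma U)(E)$ under $P\ra M$. A linear form in
\eqref{equ. orbit} therefore factors through the Jacquet module $r(\tau_\nu)$ along
$M\cap\sigma P$. On $r(\tau_\nu)$ it is equivariant for the character
$$\delta_{R(E)}^{1/2}\,\delta_{P(E)}^{-1/2}\,\delta_{(M\cap\sigma P)(E)}^{-1/2}
=|d|_E^{-1/2}$$
of $M_1(F)$, where $d$ is the sum of the roots of $T$ in $U\cap\sigma U^-$. This set
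of roots is stable under $-\sigma$, so $|d|_E$ is trivial on $M_1(F)$. Hence an
irreducible subquotient of $r(\tau_\nu)$ is $M_1(F)$-distinguished.

The real part of its central character is $\nu+e\in X^*_E(M_1)\otimes\BR$. By
Casselman's criterion for temperedness, $e$ is a nonnegative combination of the
projections of the roots in $M\cap\sigma U$. The central character is trivial on
the center of $M_1(F)$, so
$$(\nu+e)+\sigma(\nu+e)=0.$$
Fix an inner product on $X^*(T)\otimes\BR$ that is invariant under the Weyl group
and the Galois group. Then $\langle\nu,e\rangle=0$, as $\nu$ is orthogonal to the
roots of $M$. Also $\langle\nu,\sigma e\rangle\geq0$, as $\sigma e$ is a nonnegative
combination of projections of roots in $U$. Pairing the displayed equation with
$\nu$ gives
$$0\geq\langle\nu,\nu\rangle+\langle\nu,\sigma\nu\rangle
=\tfrac12\|\nu+\sigma\nu\|^2.$$
Thus $\sigma\nu=-\nu$. The roots of $M$ are exactly those orthogonal to $\nu$, so
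$\sigma M=M$ and $M_1=M$. Hence $\tau_\nu$ is $M(F)$-distinguished. So is $\tau$,
because $|\cdot|^\nu$ is trivial on $M(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. packets}]
Suppose first that $\pi$ is $H(F)$-distinguished, and write it as in Lemma
\ref{lem. langlands data}. Since $\sigma\nu=-\nu$, we have $\sigma P=P^-$. Therefore
$$\pi^\vee=J(P^-,\tau^\vee,-\nu),\qquad\pi^\sigma=J(P^-,\tau^\sigma,-\nu).$$
Apply Theorem \ref{thm. parameter}(1) to the $F$-group $M$ and to $\tau$. By
\eqref{equ. dual and conjugate}, $\varphi_{\tau^\vee}\sim\varphi_{\tau^\sigma}$ as
parameters of $M$. Hence $\Pi(\pi^\vee)=\Pi(\pi^\sigma)$.

Now suppose that $\pi$ is $\omega_H$-distinguished, and let $\pi'$ be as in
\eqref{equ. twist}. The first case gives $\Pi(\pi'^\vee)=\Pi(\pi'^\sigma)$. Since
$\mu^\sigma=\mu^{-1}$, the representations $\pi'^\vee$ and $\pi'^\sigma$ are the
twists of $\wt\pi^\vee$ and $\wt\pi^\sigma$ by the same unitary character
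$\mu\circ\xi$. Hence $\Pi(\wt\pi^\vee)=\Pi(\wt\pi^\sigma)$.

The Langlands data of $\wt\pi^\vee$ and $\wt\pi^\sigma$ are inflated from those of
$\pi^\vee$ and $\pi^\sigma$. For a Levi subgroup $M$ of $H_E$ with preimage $\wt M$,
the dual group of $\wt M$ is generated by $\wh M$ and the Galois-fixed central torus
$\wh\xi(\BG_m)$. So two parameters of $M$ that become conjugate for $\wt M$ are
already conjugate. We conclude that $\Pi(\pi^\vee)=\Pi(\pi^\sigma)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bzsv} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh,
\emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem{bmhn} A. Bertoloni Meli, L. Hamann and K. H. Nguyen,
\emph{Compatibility of the Fargues--Scholze correspondence for unitary groups},
arXiv:2207.13193.

\bibitem{bp} R. Beuzart-Plessis, \emph{On distinguished square-integrable
representations for Galois pairs and a conjecture of Prasad},
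Invent. Math. 214 (2018).

\bibitem{bpw} R. Beuzart-Plessis and C. Wan, \emph{A local twisted trace formula
for Whittaker induction of coregular symmetric pairs: the geometric side},
arXiv:2312.10845.

\bibitem{bg} K. Buzzard and T. Gee, \emph{The conjectural connections between
automorphic representations and Galois representations},
London Math. Soc. Lecture Note Ser. 414 (2014).

\bibitem{cf} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's
supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem{fs} L. Fargues and P. Scholze, \emph{Geometrization of the local
Langlands correspondence}, arXiv:2102.13459.

\bibitem{flo} B. Feigon, E. Lapid and O. Offen, \emph{On representations
distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

\bibitem{fu} C. Fu, \emph{Depth-zero local Langlands via shtukas in mixed
characteristic}, arXiv:2610.16445.

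\bibitem{gu} M. Gurevich, \emph{On a local conjecture of Jacquet, ladder
representations and standard modules}, Math. Z. 281 (2015).

\bibitem{hkw} D. Hansen, T. Kaletha and J. Weinstein, \emph{On the Kottwitz
conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).

\bibitem{kab} A. Kable, \emph{Asai $L$-functions and Jacquet's conjecture},
Amer. J. Math. 126 (2004).

\bibitem{kot} R. Kottwitz, \emph{$B(G)$ for all local and global fields},
arXiv:1401.5728.

\bibitem{la} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et
param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem{lz} V. Lafforgue and X. Zhu, \emph{D\'ecomposition au-dessus des
param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem{lr} E. Lapid and J. Rogawski, \emph{Periods of Eisenstein series: the
Galois case}, Duke Math. J. 120 (2003).

\bibitem{mi} Y. Mieda, \emph{Parity of the Langlands parameters of conjugate
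self-dual representations of $\GL(n)$ and the local Jacquet--Langlands
correspondence}, J. Inst. Math. Jussieu 19 (2020).

\bibitem{of} O. Offen, \emph{On parabolic induction associated with a $p$-adic
symmetric space}, J. Number Theory 170 (2017).

\bibitem{pe} H. Peng, \emph{Fargues--Scholze correspondence and endoscopic
classification for special orthogonal and unitary groups}, arXiv:2503.04623.

\bibitem{pr} D. Prasad, \emph{A `relative' local Langlands correspondence},
arXiv:1512.04347.

\bibitem{sv} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis
on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem{tl} Y. Takaya and M. Lin, \emph{Categorification of local relative
Langlands duality}, arXiv:2601.02258.

\bibitem{wa} C. Wang, \emph{Distinction and quadratic base change for regular
supercuspidal representations}, arXiv:2201.00447.

\bibitem{zh16} C. Zhang, \emph{Distinction of regular depth-zero supercuspidal
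$L$-packets}, arXiv:1605.00744.

\bibitem{zh20} C. Zhang, \emph{Distinguished regular supercuspidal
representations}, Math. Ann. 376 (2020).

\end{thebibliography}

\end{document}
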